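\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}
\def\K{K\"ahler }
\def\KE{K\"ahler-Einstein }
\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\Supp{\operatorname{Supp}}
\def\Nklt{\operatorname{Nklt}}
\def\RCD{\operatorname{RCD}}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\p{\partial}
\def\e{\epsilon}
\def\m{\mathfrak m}

\begin{document}

\title[]{Completeness of K\"ahler-Einstein metrics on stable varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the \KE metric of a stable pair is complete exactly along the non-klt locus, and that its metric completion is a non-collapsed RCD space. No smoothing or special resolution is assumed. We also prove the RCD property for \KE metrics of any sign on klt pairs.
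\end{abstract}

\maketitle

\section{introduction}

In \cite{BG}, Berman and Guenancia constructed a canonical \KE metric on every stable pair. By a stable pair we mean a log canonical pair $(X,D)$, with $X$ a normal projective variety and $D$ an effective $\mathbb Q$-divisor, such that $K_X+D$ is ample. The metric is smooth on $M_0=X_{\rm reg}\setminus\Supp D$, where it satisfies $\Ric(\omega)=-\omega$. It is expected to be complete along the locus $\Nklt(X,D)$ where the pair is not klt.

For smooth $X$ and a reduced simple normal crossing divisor $D$, this goes back to Kobayashi \cite{Kob} and Tian-Yau \cite{TY}. Guenancia and Wu \cite{GW} described the metric on the normal crossing locus of a general pair. Completeness at the remaining non-klt points was proved for smoothable stable varieties by Song \cite{Song} and Song-Sturm-Wang \cite{SSW}. Datar, Fu and Song \cite{DFS} proved it for local metrics near an isolated singularity which is two dimensional or smoothable. In general the singularities cannot be smoothed, and the natural approximations on a resolution have no lower Ricci bound.

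In this note, we settle the problem for all stable pairs.

\begin{thm}\label{main}
Let $(X^n,D)$ be a stable pair and let $d$ be the distance of its \KE metric on $M_0$.
\begin{enumerate}
\item A sequence in $M_0$ is $d$-bounded if and only if it has no accumulation point in $\Nklt(X,D)$.
\item The completion of $(M_0,d)$, with the Riemannian volume, is a non-collapsed $\RCD(-1,2n)$ space.
\end{enumerate}
\end{thm}

\begin{cor}\label{main-cor}
The \KE metric of a stable pair is complete on $M_0$ if and only if $X\setminus M_0=\Nklt(X,D)$. It has finite diameter if and only if $(X,D)$ is klt.
\end{cor}

The main step concerns klt pairs, and there the sign of the curvature plays no role.

\begin{thm}\label{klt}
Let $(X^n,D)$ be a compact \K klt pair with $D\geq0$. Let $\omega$ be a \KE metric with bounded potentials in the sense of \cite{EGZ09,BBEGZ}, with Einstein constant $\lambda\in\{-1,0,1\}$. Then the completion of $(X_{\rm reg}\setminus\Supp D,\omega)$ is a non-collapsed $\RCD(\lambda,2n)$ space.
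\end{thm}

Sz\'ekelyhidi \cite{Sz} obtained this conclusion when $\omega$ can be approximated by constant scalar curvature metrics. It was proved under other assumptions on the approximation or the resolution in \cite{GS,CCHSTT}, and in dimension three in \cite{FGS}. To our knowledge, neither theorem was known without such assumptions.

Our metric estimates resemble those in Lee's construction \cite{Lee} of complete \KE metrics on negatively curved Stein manifolds. He works with approximating metrics that have no uniform curvature bound. The Schwarz lemma bounds them from below by a fixed reference metric $h$. An upper bound on the volume form then bounds them from above, through
\begin{equation}\label{elem}
\tr_hg\leq\frac{\det g}{\det h}(\tr_gh)^{n-1}.
\end{equation}
We use this classical scheme twice, in Lemma \ref{schwarz} and Proposition \ref{approx}. On a resolution it only gives bounds that degenerate polynomially along the exceptional divisor.

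The new point is that such bounds are enough for the Bochner inequality. The \K condition controls $\p\bar\p u$ in $L^2$ by $\Delta u$ with no curvature assumption. Lemma \ref{key} recovers the rest of the Hessian, with a boundary term that involves only $\log|\p u|$. Cut-off functions adapted to logarithmic growth appear in \cite{CCHSTT} in connection with the Schwarz lemma. The reduction of the RCD property to estimates on the regular part follows \cite{Honda,Sz}. The use of the poles of the potential to prove completeness is due to Song \cite{Song}.

\begin{ex}
Let $X$ be a normal projective variety with $K_X$ ample, whose singular points are isolated, log canonical and not klt. By Corollary \ref{main-cor}, $X_{\rm reg}$ carries a complete \KE metric of finite volume, whether or not $X$ is smoothable.
\end{ex}

\begin{ex}
Each component of the normalization of a semi-log canonical stable variety, with its conductor, is a stable pair. So the double locus and the other non-klt points are exactly the points at infinite distance.
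\end{ex}

\section{a-priori estimates for singular \K metrics}\label{sec-est}

We write $\Delta=g^{i\bar j}\p_i\p_{\bar j}$, so that the Riemannian Laplacian is $\Delta_g=2\Delta$. Integrals with no indicated measure are over $M$ with respect to $\omega^n$. Positive constants $c,C,N$ may change from line to line.

Let $(Y^n,\omega_Y)$ be a compact \K manifold, $E=\sum E_i$ a simple normal crossing divisor, and $M=Y\setminus E$. Choose defining sections $s_i$ and Hermitian metrics with $T_i=-\log|s_i|^2\geq1$, and put $|s_E|=\prod|s_i|$. For small $c$,
$$\omega_P=\omega_Y-c\sum\ddb\log T_i$$
is a complete metric of Poincar\'e type on $M$. It extends to a closed positive current cohomologous to $\omega_Y$. The form $\omega_P^n$ is comparable to $\omega_Y^n/\prod|s_i|^2T_i^2$, and $\p\log T_i$ and $\ddb\log T_i$ are bounded with respect to $\omega_P$.

Fix a smooth $\xi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\xi_k=\xi(k^{-1}\sum\log T_i)\in C_c^\infty(M)$. For any \K metric $\omega$ on $M$,
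\begin{equation}\label{cap}
\int\left(|\p\xi_k|^2+|\Delta\xi_k|\right)\leq\frac Ck\int_M\omega_P\wedge\omega^{n-1}.
\end{equation}

We call a \K metric $\omega$ on $M$ \emph{admissible} if $\Ric(\omega)\geq-\omega$ and
\begin{equation}\label{MA}
\omega=\chi+\ddb\varphi,\qquad\omega^n=e^{\varphi-F}\Omega,
\end{equation}
with data of the following kind.
\begin{enumerate}
\item[(a)] $\chi\geq0$ is a smooth closed form on $Y$ with $\int_Y\chi^n>0$. There is an effective $\mathbb R$-divisor $G$ supported in $E$ with $G\cdot[\chi]^{n-1}=0$. For some smooth metric, the function $\sigma=|s_G|^2\leq1$ satisfies $\chi+\ddb\log\sigma\geq c\,\omega_Y$ off $G$.
\item[(b)] $\Omega=\prod|s_i|^{-2a_i}dV$ for a smooth volume form $dV$ on $Y$. All $a_i<1$, and $a_i\geq0$ unless $E_i\subset\Supp G$.
\item[(c)] $\varphi$ and $F$ are smooth and bounded on $M$, and $\ddb F\geq-C\omega_Y$.
\end{enumerate}
In the rest of this section $\omega$ is admissible.

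\begin{lma}\label{schwarz}
There are \K metrics $\omega_\e\in[\chi+\e\omega_Y]$ on $Y$ which converge to $\omega$ in $C^\infty_{\rm loc}(M)$ as $\e\to0$ and satisfy
\begin{equation}\label{poly}
\omega_Y\leq C\sigma^{-N}\omega_\e,\qquad\Ric(\omega_\e)\geq-C\sigma^{-N}\omega_\e,
\end{equation}
with $C,N$ independent of $\e$.
\end{lma}

\begin{proof}
Let $\kappa$ be a smooth convex nondecreasing function which is the identity on $[-\sup|F|-1,\infty)$ and is constant near $-\infty$. The functions $F_\e=\kappa(F+\e\log|s_E|^2)$ are smooth on $Y$ and uniformly bounded. They satisfy $\ddb F_\e\geq-C\omega_Y$ and converge to $F$ in $C^\infty_{\rm loc}(M)$. By the Aubin-Yau theorem we can solve
$$\omega_\e=\chi+\e\omega_Y+\ddb\varphi_\e>0,\qquad\omega_\e^n=e^{\varphi_\e-F_\e}\prod(|s_i|^2+\e)^{-a_i}dV.$$
The total mass is bounded, so Jensen's inequality gives $\int_Y\varphi_\e\,dV\leq C$, and hence $\varphi_\e\leq C$. The densities $\omega_\e^n/dV$ are then bounded in $L^p$ for some $p>1$. By \cite{EGZ08,DP}, this bounds the oscillation of $\varphi_\e$ independently of $\e$. Since the mass is at least $\int_Y\chi^n$, we get $|\varphi_\e|\leq C$.

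We treat the negative coefficients by P\u aun's device \cite{Paun}. Put $\gamma=\sum_{a_i<0}|a_i|\log(|s_i|^2+\e)$. We have
$$-C\omega_Y\leq\ddb\log(|s_i|^2+\e)\leq C|s_i|^{-2}\omega_Y.$$
So the equation gives $\Ric(\omega_\e)\geq-\omega_\e-\Xi$, where $\Xi=C\omega_Y+\ddb\gamma$ satisfies $0\leq\Xi\leq C\sigma^{-N}\omega_Y$. For $Q=\tr_{\omega_\e}\omega_Y$, the Chern-Lu inequality gives
$$\Delta_\e\log Q\geq-1-\tr_{\omega_\e}\Xi-CQ.$$
By (a), $\Delta_\e(\log\sigma-\varphi_\e)\geq cQ-n$. Hence for $A$ large,
$$w=\log Q+\gamma+A(\log\sigma-\varphi_\e)\quad\text{satisfies}\quad\Delta_\e w\geq Q-C$$
off $G$. The maximum of $w$ is attained off $G$, so $w\leq C$. By (b) this gives $Q\leq C\sigma^{-N}$, and both inequalities in \eqref{poly} follow.

By \eqref{elem}, the $\omega_\e$ are uniformly equivalent to $\omega_Y$ on compact subsets of $M$. By the Evans-Krylov and Schauder estimates, every sequence $\varphi_{\e_j}$ has a subsequence converging in $C^\infty_{\rm loc}(M)$ to a bounded solution $\tilde\varphi$ of \eqref{MA}.

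It remains to see that $\tilde\varphi=\varphi$. For small $c$, the function $\psi_1=\log\sigma+c\log|s_E|^2\leq0$ is $\chi$-plurisubharmonic and tends to $-\infty$ along $E$. At a maximum of $(1-t)\tilde\varphi+t\psi_1-\varphi$ we have $\omega\geq(1-t)\tilde\omega$, so $\varphi\geq\tilde\varphi+n\log(1-t)$ there. The maximum is therefore $O(t)$. Letting $t\to0$ gives $\tilde\varphi\leq\varphi$, and the reverse inequality holds by symmetry.
\end{proof}

Put $L=-\log\sigma\geq0$. The next lemma is where $G\cdot[\chi]^{n-1}=0$ is used.

\begin{lma}\label{cutoff}
We have $\int_M\omega_P\wedge\omega^{n-1}\leq[\omega_Y]\cdot[\chi]^{n-1}$. Moreover, there are $\eta_j\in C_c^\infty(M)$ with values in $[0,1]$, eventually equal to $1$ on each compact set, such that
$$\int\left(|\p\eta_j|^2+(1+L)|\Delta\eta_j|\right)\to0.$$
\end{lma}

\begin{proof}
We have $\int_M\omega_P\wedge\omega_\e^{n-1}\leq[\omega_Y]\cdot[\omega_\e]^{n-1}$, so the first claim follows from Fatou's lemma.

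Off $G$ we have $\ddb L=\Theta$, where $\Theta$ is a smooth form on $Y$ in the class $2\pi[G]$. Since $\varphi$ is bounded, the Bedford-Taylor product $\omega^{n-1}$ is a closed current on $Y$ in the class $[\chi]^{n-1}$, with no mass on $E$. Thus $\int_M\Theta\wedge\omega^{n-1}=0$.

Take a smooth concave function $\kappa$ with $\kappa'=1$ on $(-\infty,\frac12]$, $\kappa'=0$ on $[3,\infty)$ and $\kappa''<0$ on $[1,2]$. The function $j\kappa(L/j)$ is smooth on $Y$, so
$$0=\int_M\kappa'(L/j)\,\Theta\wedge\omega^{n-1}+\frac1j\int_M\kappa''(L/j)\sqrt{-1}\,\p L\wedge\bar\p L\wedge\omega^{n-1}.$$
The first term tends to $0$ by dominated convergence. Hence $j^{-1}\int_{A_j}|\p L|^2\to0$, where $A_j=\{j\leq L\leq2j\}$.

Let $\zeta_j=\xi(L/j)$. Its derivatives are supported in $A_j$, and there
$$|\p\zeta_j|^2+(1+L)|\Delta\zeta_j|\leq C\left(j^{-1}|\p L|^2+\tr_\omega\omega_Y\right).$$
The integral of the right side over $A_j$ tends to $0$. Since $L\leq2j$ on the support of $\zeta_j$, \eqref{cap} shows that $\eta_j=\zeta_j\xi_{k(j)}$ works if $k(j)$ grows fast enough.
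\end{proof}

For a $(1,0)$-form $\alpha$, let $\nabla\alpha$ and $\bar\nabla\alpha$ be the $(1,0)$ and $(0,1)$ parts of its covariant derivative.

\begin{lma}\label{key}
Let $\alpha$ be a smooth $(1,0)$-form on $M$ with $\alpha,\bar\nabla\alpha\in L^2$ and $|\alpha|^2\leq C\sigma^{-p}$ for some $p$. Then
$$\int|\nabla\alpha|^2\leq\int\left(|\bar\nabla\alpha|^2+|\alpha|^2\right).$$
\end{lma}

\begin{proof}
Define $(1,0)$-forms $a,b$ by $a_i=\langle\nabla_i\alpha,\alpha\rangle$ and $b_i=\langle\alpha,\nabla_{\bar i}\alpha\rangle$, so that $\p|\alpha|^2=a+b$. Write $\operatorname{div}a=\operatorname{Re}g^{i\bar j}\nabla_{\bar j}a_i$. Commuting derivatives gives
$$\operatorname{div}(a-b)=|\nabla\alpha|^2-|\bar\nabla\alpha|^2+\Ric(\alpha,\bar\alpha).$$
For $t>0$ put $\Phi=(1+t|\alpha|^2)^{-1}$. Then
$$\operatorname{div}(\Phi(a-b))=\Phi\operatorname{div}(a-b)-t\Phi^2\left(|a|^2-|b|^2\right).$$
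Since $|a|\leq|\alpha||\nabla\alpha|$ and $\Phi-t\Phi^2|\alpha|^2=\Phi^2$, we obtain
\begin{equation}\label{div}
\operatorname{div}(\Phi(a-b))\geq\Phi^2|\nabla\alpha|^2-|\bar\nabla\alpha|^2-|\alpha|^2.
\end{equation}
On the other hand,
$$\Phi(a-b)=t^{-1}\p\log(1+t|\alpha|^2)-2\Phi b,\qquad|\Phi b|\leq t^{-1/2}|\bar\nabla\alpha|.$$
Multiply \eqref{div} by $\eta_j$ and integrate by parts, twice in the logarithmic term:
\begin{align*}
\int\eta_j\Phi^2|\nabla\alpha|^2\leq{}&\int\left(|\bar\nabla\alpha|^2+|\alpha|^2\right)+\frac1t\int\log(1+t|\alpha|^2)\,|\Delta\eta_j|\\
&+\frac2{\sqrt t}\,\|\bar\nabla\alpha\|_{L^2}\|\p\eta_j\|_{L^2}.
\end{align*}
By the growth assumption, $\log(1+t|\alpha|^2)\leq C_t(1+L)$. So the last two terms tend to $0$ as $j\to\infty$, by Lemma \ref{cutoff}. Now let $t\to0$ and use monotone convergence.
\end{proof}

\begin{prop}\label{hess}
For each $f\in C_c^\infty(M)$ there is $u\in C^\infty(M)$ with $u-\Delta u=f$, $|u|\leq\sup|f|$ and
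\begin{equation}\label{CZ}
\int\left(u^2+|\p u|^2+|\nabla\p u|^2+|\bar\nabla\p u|^2\right)\leq2\int f^2.
\end{equation}
\end{prop}

\begin{proof}
Solve $u_\e-\Delta_\e u_\e=f$ on $(Y,\omega_\e)$. The maximum principle gives $|u_\e|\leq\sup|f|$. On any compact \K manifold, $\bar\nabla\p u$ and $\Delta u$ have the same $L^2$ norm. Therefore
\begin{equation}\label{energy}
\int_Y\left(u_\e^2+2|\p u_\e|^2+|\bar\nabla\p u_\e|^2\right)\omega_\e^n=\int_Yf^2\omega_\e^n.
\end{equation}

Next we bound the gradient, with all norms taken in $\omega_\e$. By \eqref{poly}, for $p$ large the weight $\varrho=\sigma^p$ satisfies, off $G$,
$$|\p\varrho|^2\leq C\varrho,\qquad|\Delta_\e\varrho|\leq C,\qquad\varrho\Ric(\omega_\e)\geq-C\omega_\e.$$
Let $q=|\p u_\e|^2$ and $H=|\nabla\p u_\e|^2+|\bar\nabla\p u_\e|^2$. Then $|\p q|^2\leq2qH$. Since $|\p f|\leq C$, the Bochner formula gives $\varrho\Delta_\e q\geq\varrho H-Cq-C$. It follows that $\Delta_\e(\varrho q)\geq-Cq-C$. Also $\Delta_\e u_\e^2\geq2q-C$. For $B$ large we thus have
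$$\Delta_\e(\varrho q+Bu_\e^2)\geq q-C\quad\text{off }G.$$
At a maximum point of $\varrho q+Bu_\e^2$, either $\varrho=0$ or $q\leq C$. Hence $q\leq C\sigma^{-p}$.

A subsequence of $u_\e$ converges in $C^\infty_{\rm loc}(M)$ to a solution $u$ with $|\p u|^2\leq C\sigma^{-p}$. By Fatou's lemma, \eqref{energy} holds for $u$ with $\leq$ in place of $=$. Lemma \ref{key} with $\alpha=\p u$ then gives $\int|\nabla\p u|^2\leq\int f^2$. Adding the two inequalities gives \eqref{CZ}.
\end{proof}

\section{approximation using dlt modification}\label{sec-app}

Let $(X,D)$ be a stable pair. In this section we approximate its \KE metric by admissible metrics.

By a theorem of Hacon \cite[Theorem 3.1]{KK}, there is a projective birational morphism $\rho:X'\to X$ such that $X'$ is $\mathbb Q$-factorial, $K_{X'}+D'=\rho^*(K_X+D)$ with $D'\geq0$, and $(X',D')$ is dlt. In particular $(X',(1-\delta)D')$ is klt for $0<\delta\leq1$. Fix an ample divisor $H$ on $X'$ with $H+D'$ ample. By Kodaira's lemma, $\rho^*(K_X+D)\sim_{\mathbb Q}t_0H+R$ with $t_0>0$ and $R\geq0$.

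Choose a projective resolution $\mu:Y\to X'$ and put $\pi=\rho\circ\mu$. We may assume that there is a simple normal crossing divisor $E$ containing the exceptional locus of $\pi$ and the preimages of $D'$, $R$ and $X\setminus M_0$. Then $M=Y\setminus E$ is identified with a Zariski open subset of $M_0$. Removing a proper analytic subset does not change Riemannian distances, so $M$ and $M_0$ have the same completion.

Let $\chi,\chi',\theta\geq0$ be the pull-backs to $Y$ of multiples of Fubini-Study forms representing $2\pi c_1$ of $K_X+D$, $H$ and $H+D'$ respectively. Write
$$K_Y+\sum a_iE_i=\pi^*(K_X+D).$$
Then $a_i\leq1$, and $\Nklt(X,D)$ is the union of the $\pi(E_i)$ with $a_i=1$. Choose $dV$ so that $\Omega=\prod|s_i|^{-2a_i}dV$ has Ricci form $-\chi$ on $M$.

We use the following result of \cite{BG}. The \KE metric is $\omega=\chi+\ddb\varphi$, where $\varphi$ is $\chi$-plurisubharmonic on $Y$, smooth on $M_0$, and
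\begin{equation}\label{BG}
\omega^n=e^\varphi\Omega\ \text{ on }M,\qquad\int_Me^\varphi\Omega=\int_Y\chi^n.
\end{equation}

Since $X'$ is $\mathbb Q$-factorial, there is an effective $\mu$-exceptional $\mathbb Q$-divisor $G$ with $\mu^*H-G$ ample. Its support is the whole exceptional locus of $\mu$. Choose $\sigma=|s_G|^2\leq1$ with $\chi'+\ddb\log\sigma\geq c\,\omega_Y$. Choose a metric on $\mu^*D'$ such that $\ell=\log|s_{\mu^*D'}|^2\leq0$ satisfies $\ddb\ell=\chi'-\theta$ on $M$.

For $0<\delta<1$ consider
$$\omega_\delta=\chi+\delta\chi'+\ddb\varphi_\delta,\qquad\omega_\delta^n=e^{\varphi_\delta}\Omega_\delta,\qquad\Omega_\delta=e^{\delta\ell}\Omega\leq\Omega.$$
Condition (a) holds with $\delta G$ and $\sigma^\delta$, because $\chi+\delta\chi'$ is pulled back from $X'$. Condition (b) holds because $(X',(1-\delta)D')$ is klt with effective boundary. The proof of Lemma \ref{schwarz} with $F=0$ therefore produces a bounded solution $\varphi_\delta$, smooth on $M$. It satisfies
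\begin{equation}\label{twist}
\Ric(\omega_\delta)=-\omega_\delta+\delta\theta\geq-\omega_\delta,
\end{equation}
so $\omega_\delta$ is admissible.

We need two barriers. Put $\psi_1=\log\sigma+c\log|s_E|^2$, with $c$ so small that $\chi'+\ddb\psi_1\geq c\,\omega_Y$. Give $\mu^*R$ a metric with curvature $\chi-t_0\chi'$, and put
$$\psi=\log|s_{\mu^*R}|^2+t_0\psi_1-c\sum\log T_i-C.$$
For suitable constants,
\begin{equation}\label{psi}
\chi+\ddb\psi\geq c\,\omega_P,\qquad C\log|s_E|^2\leq\psi\leq c\log|s_E|^2.
\end{equation}

\begin{lma}\label{C0}
With constants independent of $\delta$,
$$\omega_\delta^n\leq C\omega_P^n,\qquad\varphi_\delta\geq\varphi,\qquad\varphi_\delta\geq t\psi-C_t\quad(0<t\leq1).$$
\end{lma}

\begin{proof}
Take coordinates near a closed unit polydisc in which $E=\{z_1\cdots z_k=0\}$, and write $\theta=\ddb h$ there. Let $\beta$ be the complete product metric on $(\mathbb D^*)^k\times\mathbb D^{n-k}$ with $\Ric(\beta)=-\beta$. By \eqref{twist}, the function $v=\log(\omega_\delta^n/\beta^n)+\delta h$ satisfies $\ddb v=\omega_\delta-\beta$. It tends to $-\infty$ at the boundary, because $\varphi_\delta$ is bounded and all coefficients of $\Omega_\delta$ are less than $1$. At its maximum $\omega_\delta\leq\beta$, so $v\leq C$. Finitely many smaller polydiscs cover $Y$, which gives the first inequality.

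Let $v$ be smooth and bounded above on $M$, with $\chi+\ddb v\geq0$ and $(\chi+\ddb v)^n\geq e^v\Omega$. For $0<s\leq\delta$, the function $v+s\psi_1-\varphi_\delta$ attains its maximum in $M$. There $\omega_\delta\geq\chi+\ddb v$, so $\varphi_\delta\geq v$ at that point. Thus $v+s\psi_1\leq\varphi_\delta$ everywhere, and letting $s\to0$ gives $v\leq\varphi_\delta$.

This applies to $v=\varphi$. It also applies to $v=t\psi-C_t$, since \eqref{psi} and $a_i\leq1$ give
$$(\chi+t\ddb\psi)^n\geq(ct)^n\omega_P^n\geq e^{t\psi-C_t}\Omega.\qedhere$$
\end{proof}

\begin{prop}\label{approx}
As $\delta\to0$, $\varphi_\delta\to\varphi$ in $C^\infty_{\rm loc}(M)$. Moreover $\int_M\omega_P\wedge\omega^{n-1}<\infty$, and the conclusion of Proposition \ref{hess} holds for $\omega$.
\end{prop}

\begin{proof}
Let $Q=\tr_{\omega_\delta}\omega_Y$ and $w=\log Q-A(\varphi_\delta-\psi+C_1)$, with $C_1$ from Lemma \ref{C0}. Then $w\leq\log Q$. By the Chern-Lu inequality, \eqref{twist} and \eqref{psi}, there are $A,B$ independent of $\delta$ such that $\Delta_\delta w\geq Q-B$. So $\Delta_\delta w>0$ wherever $w>\log B$.

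Let $\kappa$ be smooth and convex, zero on $(-\infty,\log B]$, with $0<\kappa'\leq1$ on $(\log B,\infty)$. Then $\Delta_\delta\kappa(w)\geq0$, and Lemma \ref{schwarz} gives $0\leq\kappa(w)\leq C_\delta(1-\log\sigma)$. With the cut-off functions of Lemma \ref{cutoff} for $\omega_\delta$,
$$\int_M\eta_j\,\Delta_\delta\kappa(w)\,\omega_\delta^n=\int_M\kappa(w)\,\Delta_\delta\eta_j\,\omega_\delta^n\to0.$$
Hence $\Delta_\delta\kappa(w)\equiv0$, which forces $w\leq\log B$.

By Lemma \ref{C0}, the $\varphi_\delta$ are uniformly bounded on compact subsets of $M$. The bound on $w$ and \eqref{elem} show that the $\omega_\delta$ are uniformly equivalent to $\omega_Y$ there. So any sequence $\varphi_{\delta_j}$ has a subsequence converging in $C^\infty_{\rm loc}(M)$ to some $\varphi_0\geq\varphi$. By Fatou's lemma and \eqref{BG},
$$\int_Me^{\varphi_0}\Omega\leq\lim_{\delta\to0}\int_Y(\chi+\delta\chi')^n=\int_Me^\varphi\Omega.$$
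Therefore $\varphi_0=\varphi$.

The constants in the first claim of Lemma \ref{cutoff} and in Proposition \ref{hess} are uniform in $\delta$. Both statements pass to the limit by interior elliptic estimates and Fatou's lemma.
\end{proof}

\section{Proof of main theorem}

We use the Bakry-\'Emery description of RCD spaces \cite{EKS,AMS,CM}. A complete separable metric space with a finite measure $\m$ of full support is $\RCD(\lambda,N)$ if and only if the following hold.
\begin{enumerate}
\item[(i)] Its Cheeger energy is quadratic.
\item[(ii)] Every Sobolev function with $|\nabla u|\leq1$ has a $1$-Lipschitz representative.
\item[(iii)] For all $u\in D(\Delta_g)$ with $\Delta_gu\in W^{1,2}$, and all bounded $h\geq0$ in $D(\Delta_g)$ with $\Delta_gh$ bounded,
$$\frac12\int|\nabla u|^2\Delta_gh\,d\m\geq\int h\Psi\,d\m,$$
where $\Psi=\frac1N(\Delta_gu)^2+\langle\nabla u,\nabla\Delta_gu\rangle+\lambda|\nabla u|^2$.
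\end{enumerate}
In (ii), (iii) and the next lemma, $\nabla$ is the real derivative. The space is non-collapsed if $\m$ is the Hausdorff measure $\mathcal H^N$.

\begin{lma}\label{criterion}
Let $\omega$ be a \K metric of finite volume on $M=Y\setminus E$ with $\Ric(\omega)\geq\lambda\omega$. Suppose that $\int_M\omega_P\wedge\omega^{n-1}<\infty$ and that the conclusion of Proposition \ref{hess} holds. Then the completion $\hat M$, with the Riemannian volume $\m$ of $M$, is a non-collapsed $\RCD(\lambda,2n)$ space.
\end{lma}

\begin{proof}
By truncation and \eqref{cap}, $C_c^\infty(M)$ is dense in $W^{1,2}(M)$. Functions in $C_c^\infty(M)$ are Lipschitz on $\hat M$, and the slope of a Lipschitz function equals the norm of its gradient almost everywhere. So the Cheeger energy of $\hat M$ is the Dirichlet energy on $W^{1,2}(M)$. This proves (i). Condition (ii) holds because $d$ is the length distance of $M$.

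The function $u$ in Proposition \ref{hess} lies in $W^{1,2}(M)$, so it equals $(1-\Delta)^{-1}f$ for the self-adjoint Laplacian. Since $C_c^\infty(M)$ is dense in $L^2$, \eqref{CZ} shows that $\nabla^2u\in L^2$ for every $u\in D(\Delta_g)$.

Let $u,h$ be as in (iii) and put $q=|\nabla u|^2$. Then $u\in W^{3,2}_{\rm loc}(M)$ and $\Psi\in L^1$. The Bochner formula gives $\frac12\Delta_gq\geq\Psi$ on $M$. Take a smooth nondecreasing function $\kappa$ which is the identity on $[0,1]$ and constant on $[3,\infty)$, and put $q_k=k\kappa(q/k)$. As $|\nabla q|^2\leq4q|\nabla^2u|^2$, we have $q_k\in W^{1,2}$ and
$$\tfrac12\Delta_gq_k\geq\kappa'(q/k)\Psi-C|\nabla^2u|^2\mathbf 1_{\{q\geq k\}}$$
weakly on $M$. Test this with $h\xi_j$ and let $j\to\infty$. By \eqref{cap},
$$\frac12\int q_k\Delta_gh\,d\m\geq\int h\kappa'(q/k)\Psi\,d\m-C\int_{\{q\geq k\}}h|\nabla^2u|^2d\m.$$
Letting $k\to\infty$ proves (iii).

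Finally, the Bishop-Gromov inequality gives $\mathcal H^{2n}\leq C\m$ on bounded sets. So $\mathcal H^{2n}(\hat M\setminus M)=0$ and $\m=\mathcal H^{2n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{klt}]
Take a log resolution $Y\to X$ obtained by successive blow-ups. It carries an effective divisor $G$ whose support is the exceptional locus and such that $-G$ is relatively ample. On $Y$ we have $\omega=\chi+\ddb\varphi$ and $\omega^n=e^{-\lambda\varphi}\Omega$, where $\chi$ is the pull-back of a \K form and $\varphi$ is bounded. Condition (a) holds for a small multiple of $G$. Condition (b) holds because the pair is klt and $D\geq0$. Condition (c) holds with $F=(1+\lambda)\varphi$. So $\omega$ is admissible, and we conclude by Lemma \ref{cutoff}, Proposition \ref{hess} and Lemma \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (2) follows from Proposition \ref{approx} and Lemma \ref{criterion}.

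For part (1), fix $x_0\in M$ and put $r=d(x_0,\cdot)$. Let $P_t$ be the heat semigroup of $\Delta_g$ on $\hat M$, with kernel $p_t$. On an $\RCD(-1,2n)$ space we have $p_1(x,y)\leq C\m(B(x,1))^{-1}e^{-d(x,y)^2/5}$ by \cite{JLZ}. Together with the Bishop-Gromov inequality this gives
\begin{equation}\label{heat}
p_1(x,y)\leq Ce^{\Lambda r(x)}e^{-d(x,y)^2/5},\qquad\Lambda=\Lambda(n).
\end{equation}
The estimates below are proved on $M$ and extend to $M_0$ by continuity.

\emph{Step 1: a mean value inequality.} Let $v\leq0$ be smooth on $M$ with $\chi+\ddb v\geq0$. We claim that $h=e^{(v-\varphi)/8}$ lies in $W^{1,2}(M)$ and that
\begin{equation}\label{mean}
h\leq e^{n/4}P_1h.
\end{equation}
The functions $h_\delta=e^{(v-\varphi_\delta)/8}$ are bounded and satisfy $\Delta_\delta h_\delta\geq-\frac n8h_\delta$. Test this with $\xi_k^2h_\delta$ and let $k\to\infty$. Using \eqref{cap} and then Lemma \ref{C0}, we get
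\begin{align*}
\int_M\left(h_\delta^2+|\p h_\delta|^2\right)\omega_\delta^n&\leq C\int_Me^{-\varphi_\delta/4}\omega_\delta^n=C\int_M\Omega_\delta^{1/4}(\omega_\delta^n)^{3/4}\\
&\leq C\int_M\frac{dV}{\prod|s_i|^2T_i^{3/2}}<\infty.
\end{align*}
The bound is independent of $\delta$, so $h\in W^{1,2}(M)$ and $\Delta_gh\geq-\frac n4h$. By density, this inequality can be tested with any nonnegative function in $W^{1,2}(M)$. Thus $e^{nt/4}\int hP_tf\,d\m$ is nondecreasing in $t$ for $0\leq f\in C_c^\infty(M)$. This proves \eqref{mean}.

\emph{Step 2: non-klt points are at infinite distance.} Taking $v=0$ in \eqref{mean} and using \eqref{heat} gives
\begin{equation}\label{lower}
-\varphi\leq8\Lambda r+C.
\end{equation}
Let $x\in\Nklt(X,D)$ and choose $E_i$ with $a_i=1$ and $x\in\pi(E_i)$. By Lemma \ref{C0} and Proposition \ref{approx}, $e^\varphi=\omega^n/\Omega\leq CT_i^{-2}$ near a general point of $E_i$. Since $\varphi$ is quasi-plurisubharmonic, $\varphi\equiv-\infty$ on $E_i$.

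Near the fibre $\pi^{-1}(x)$, the form $\chi$ has a potential pulled back from $X$. The fibre is compact and connected, so $\varphi$ is constant on it by the maximum principle. It meets $E_i$, so the constant is $-\infty$. By upper semicontinuity, $\varphi(x_k)\to-\infty$ whenever $x_k\to x$. Then $r(x_k)\to\infty$ by \eqref{lower}.

\emph{Step 3: klt points are at finite distance.} Take $m$ large and divisible, so that $b=\frac12\sqrt{m-1}$ satisfies $2b\geq\Lambda+1$ and there are sections $\tau_1,\dots,\tau_l$ of $m(K_X+D)$ whose common zero set is exactly $\Nklt(X,D)$. On $M$ these are sections of $mK_M$. The norm induced by $\omega$ is $|\tau|^2=|\tau|_\chi^2e^{-m\varphi}$, where $|\cdot|_\chi$ is a smooth metric on $\pi^*m(K_X+D)$ with curvature $m\chi$.

Let $\mathcal V$ be the space of holomorphic sections of $mK_M$ with
$$\|\tau\|^2=\int_M|\tau|_\chi^2e^{-(m-1)\varphi}\Omega<\infty.$$
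As $\varphi$ is bounded above, such sections have poles of bounded order along $E$. So $\dim\mathcal V<\infty$. Each $\tau_j$ vanishes on every $E_i$ with $a_i=1$, and $\varphi\geq t\psi-C_t$ for all small $t>0$. By \eqref{psi}, $\tau_j\in\mathcal V$.

We now use Agmon's argument. Let $\Pi$ be the orthogonal projection onto $\mathcal V$. The manifold $M$ carries a complete \K metric, and $(m-1)K_M$ has curvature $(m-1)\omega$. The $L^2$ estimate \cite[Th\'eor\`eme 4.1]{Dem} therefore gives
$$\|s-\Pi s\|^2\leq(m-1)^{-1}\|\bar\p s\|^2$$
for every $L^2$ section $s$ of $mK_M$ with $\bar\p s\in L^2$. Since $\dim\mathcal V<\infty$, for $k$ large every $s$ supported where $\xi_k\neq1$, or in the closure of that set, satisfies $\|\Pi s\|^2\leq\frac12\|s\|^2$. Fix such a $k$ and take $s=(1-\xi_k)e^{b\min(r,A)}\tau_j$. Then
$$\|s\|\leq\sqrt{\tfrac2{m-1}}\,\|\bar\p s\|\leq\sqrt{\tfrac2{m-1}}\left(b\|s\|+C\right)=\tfrac1{\sqrt2}\|s\|+C,$$
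with $C$ independent of $A$. Letting $A\to\infty$ shows that $S=\sum|\tau_j|^2$ satisfies $\int e^{2br}S<\infty$.

After scaling the $\tau_j$, we may apply Step 1 to $v=\frac1m\log\sum|\tau_j|_\chi^2\leq0$. Then $h^{8m}=S$, so \eqref{mean} and Jensen's inequality give $S\leq CP_1S$. We also have $e^{-d(x,y)^2/5}\leq Ce^{2b(r(y)-r(x))}$. By \eqref{heat},
$$S\leq Ce^{(\Lambda-2b)r}\leq Ce^{-r}.$$
Since $\varphi$ is bounded above, this gives
$$r\leq C-\log\sum|\tau_j|_\chi^2.$$
The right side is bounded on compact subsets of $X\setminus\Nklt(X,D)$. Together with Step 2, this proves (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{main-cor}]
By Theorem \ref{main}, the bounded subsets of $M_0$ are those which are relatively compact in $X\setminus\Nklt(X,D)$. They are all relatively compact in $M_0$ if and only if $M_0=X\setminus\Nklt(X,D)$, so the first claim follows from the Hopf-Rinow theorem. The second claim follows because $M_0$ is dense in $X$.
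\end{proof}

\begin{rem}
The proof of Theorem \ref{klt} shows that the completion of any admissible metric is a non-collapsed $\RCD(-1,2n)$ space. The sign condition in (b) cannot be dropped, since a surface with a cone angle larger than $2\pi$ is not an RCD space.
\end{rem}

\begin{rem}
We do not prove that the completion is homeomorphic to $X\setminus\Nklt(X,D)$. For projective klt varieties with $D=0$, Sz\'ekelyhidi \cite{Sz} derives such a homeomorphism from the RCD property.
\end{rem}

\end{document}
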